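\documentclass{article}
\usepackage[margin=1.4in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{times,amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\var}{\operatorname{var}}
\newcommand{\Id}{\mathrm{Id}}

\begin{document}

\title{Approximate counting for disjunctive formulas and pairwise models at less than Monte Carlo cost by recombination of samples}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Monte Carlo sampling estimates an expectation to accuracy \(\eps\) at a cost proportional to \(\eps^{-2}\), which is optimal when the integrand is a black box. Fully polynomial schemes for the probability of a formula in disjunctive normal form have so far had the same dependence on \(\eps\), although the integrand is then given explicitly. We show that this dependence is not optimal. Up to a fixed polynomial in the size of the input, relative error \(\eps\) is attained at cost \(\eps^{-2}2^{-\Omega(\sqrt{\log(1/\eps)})}\) for every formula and every product distribution, and at cost \(\eps^{-2+\Omega(1/k)}\) for width \(k\) and uniform bits. For width two, and for additive approximation of the normalized partition function of any pairwise model with factors of modulus at most one, the cost is \(\eps^{-2\omega/3}\le\eps^{-1.59}\), where \(\omega\) is the matrix multiplication exponent. For the distribution function of any pairwise statistic it is \(\eps^{-1.66}\). The main tool is an unbiased estimator that recombines \(s\) samples of size \(M\) into product grids and has variance of order \(M^{-s}\) for every integrand.
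\end{abstract}

\noindent\textbf{Keywords:} Approximate counting, disjunctive normal form, double robustness, fast matrix multiplication, Hoeffding decomposition, partition function

\section{Introduction}
\label{sec:intro}

Many counting problems ask for the expectation of a known function of \(n\) independent variables. The standard example is the probability that a formula in disjunctive normal form with \(m\) terms is true, which arises in reliability theory and in probabilistic databases. Exact evaluation is \#P-hard, but Karp and Luby (1983) gave a sampling scheme with relative error \(\eps\), and Karp, Luby and Madras (1989) brought its cost down to \(O(nm\eps^{-2})\). The factor \(\eps^{-2}\) is necessary for estimating the mean of an arbitrary bounded function from its values (Canetti, Even and Goldreich, 1995). That lower bound does not apply to an algorithm that can read the formula, and it leaves open whether such an algorithm can do better.

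To our knowledge, no fully polynomial scheme for general disjunctive formulas has improved on \(\eps^{-2}\) by more than logarithmic factors. Recent schemes reduce the work spent on the formula (Soos et al., 2024; Burkhardt, Harris and Schmitt, 2026), and the deterministic algorithm of Gopalan, Meka and Reingold (2013) is superpolynomial in \(1/\eps\). The same factor appears in exponential-time counting and in reductions from counting to decision (Schmitt and Wanka, 2013; Dell and Lapinska, 2021). Improvements over sampling are known under further structure, for example for spin systems with strong decay of correlations (Anand et al., 2025). Sampling has also been combined with fast matrix multiplication to count triangles (T\v{e}tek, 2022), where the number of variables is fixed.

Our aim is to lower the dependence on \(\eps\) while keeping a fixed polynomial dependence on the input. For arbitrary disjunctive formulas we save a factor that exceeds every power of \(\log(1/\eps)\), and for bounded width and uniform bits we lower the exponent. When the variables interact in pairs, we lower the exponent to an absolute constant, with no condition on the interaction graph, the alphabets or the marginal distributions. The last class includes homomorphism densities, amplitudes of commuting two-qubit quantum circuits and the p-values of kernel permutation tests.

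We proceed in two steps. The first step replaces the Monte Carlo sample by polynomially many product grids, at a polynomial loss in variance. Averaging over a single random grid, as in product-form estimation (Kuntz, Crucinio and Johansen, 2022), is not enough: the variance is then governed by the side of the grid and not by its number of points. We remove the responsible terms by a telescoping expansion whose remainder is a product of independent errors. The expansion is a discrete Duhamel formula (Gill and Johansen, 1990), and product remainders are the basis of doubly robust and higher-order estimation (Bang and Robins, 2005; Robins et al., 2008). For two variables and two samples our estimator is the debiasing rule that Gopalan et al.\ (2025) use to save communication. What is needed here is a version for any number of variables and samples that integrates out only a bounded number of coordinates at a time. The second step sums over each grid without visiting its points, using exact counting methods due to Ne\v{s}et\v{r}il and Poljak (1985), Williams (2005), Abboud, Williams and Yu (2015) and Chan and Williams (2021).

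\section{Setting and notation}
\label{sec:setting}

Let \(X=(X_1,\ldots,X_n)\) have independent coordinates. The variable \(X_i\) takes values in a set \(\X_i\) with at most \(q\) elements and has a known distribution \(\mu_i\). We write \(\X=\prod_i\X_i\) and \(\mu=\bigotimes_i\mu_i\). For \(0\le a\le b\le n\), put
\[
x_{a:b}=(x_{a+1},\ldots,x_b),\qquad
\X_{a:b}=\prod_{a<i\le b}\X_i,\qquad
\mu_{a:b}=\bigotimes_{a<i\le b}\mu_i ,
\]
where \(\X_{a:a}\) consists of a single point. For \(F:\X\to\mathbb{C}\) and a signed measure \(Q\), we write \(QF=\int F\,dQ\), \(\|F\|^2=\mu|F|^2\) and \(\var(F)=\|F-\mu F\|^2\). The operator \(E_i\) integrates out coordinate \(i\) with respect to \(\mu_i\). The Hoeffding decomposition (see Efron and Stein, 1981) is the orthogonal sum
\begin{equation}
F=\sum_{S\subset\{1,\ldots,n\}}F_S,\qquad
F_S=\prod_{i\in S}(\Id-E_i)\prod_{i\notin S}E_i\,F ,
\label{eq:hoeffding}
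\end{equation}
so that \(\var(F)=\sum_{S\ne\emptyset}\|F_S\|^2\).

The cost of an algorithm is its number of arithmetic operations, comparisons and random draws, the draws being from a given finite distribution or uniform on the unit circle. Division with remainder is applied only to integers whose length is polynomial in the input size and \(\log(1/\eps)\). Logarithms are to base two, \(0<\eps<1/2\), and \(\poly\) denotes a polynomial that depends neither on the instance nor on \(\eps\). We fix \(\omega\in(2,3)\) such that two \(M\times M\) matrices can be multiplied at cost \(O(M^\omega)\). Numerical exponents refer to the admissible value \(\omega=2.372\) (Vassilevska Williams et al., 2024).

\section{Targets of estimation}
\label{sec:targets}

A \emph{term} is a function \(T(x)=\prod_i\one\{x_i\in A_i\}\) with \(A_i\subset\X_i\). Its \emph{width} is the number of \(i\) with \(A_i\ne\X_i\). Given terms \(T_1,\ldots,T_m\), our first target is
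\[
p=\mu\{x: T_j(x)=1\text{ for some }j\}.
\]
For uniform bits, \(2^np\) is the number of satisfying assignments of a formula in disjunctive normal form. We discard terms of probability zero and assume that at least one term remains.

\begin{theorem}[Disjunctive formulas]
\label{thm:dnf}
An estimator \(\hat p\) with \(\Pr(|\hat p-p|\le\eps p)\ge2/3\) can be computed at the following costs.
\begin{enumerate}
\item[(a)] For arbitrary terms and marginals, the cost is
\[
\poly(n,m,q)\,\eps^{-2+1/\{100\log(m+1)\}} .
\]
In particular, it is at most \(\poly(n,m,q)\,\eps^{-2}\,2^{-\sqrt{\log(1/\eps)}/5}\).
\item[(b)] For terms of width at most two and arbitrary marginals, the cost is \(\poly(n,m,q)\,\eps^{-2\omega/3}\).
\item[(c)] For terms of width at most a fixed \(k\) and uniform bits, the cost is \(O_k\{\poly(n,m)\,\eps^{-2+c/k}\}\), with an absolute constant \(c>0\).
\end{enumerate}
\end{theorem}

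We call \(F\) a \emph{pairwise product} if
\[
F(x)=\prod_{1\le i\le j\le n}f_{ij}(x_i,x_j)
\]
for given complex tables \(f_{ij}\). Our second target is the normalized partition function \(\mu F\).

\begin{theorem}[Pairwise products]
\label{thm:pair}
For every pairwise product \(F\) and every \(N\ge1\), an unbiased estimator of \(\mu F\) with variance at most \(\var(F)/N\) can be computed at cost \(O(q^2n^6N^{\omega/3})\). In particular, if \(|F|\le1\), root mean squared error \(\eps\) is attained at cost \(O(q^2n^6\eps^{-2\omega/3})\), where \(2\omega/3<1.59\).
\end{theorem}

\begin{remark}[Examples]
The homomorphism density of a graph on \(n\) vertices in a graph on \(q\) vertices is of this form, with both graphs part of the input. So is every output amplitude of an instantaneous quantum polynomial-time circuit with arbitrary diagonal one- and two-qubit gates (Bremner, Montanaro and Shepherd, 2016). If \(F\) is the indicator of the solutions of a system of pairwise constraints and \(\mu F\ge\rho\) for a given \(\rho>0\), then \(\var(F)\le\mu F\), and relative error \(\eps\) costs \(\poly(n,q)(\rho\eps^2)^{-\omega/3}\).
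\end{remark}

Finally, a \emph{pairwise statistic} is a sum
\[
W(x)=\sum_{1\le i\le j\le n}w_{ij}(x_i,x_j)
\]
with given integer tables satisfying \(|w_{ij}|<2^B\) for an integer \(B\ge1\). Our third target is \(\mu\{W\ge0\}\). Any other integer threshold can be absorbed into \(w_{11}\). For binary variables this is the acceptance probability of a quadratic threshold function.

\begin{theorem}[Pairwise statistics]
\label{thm:cdf}
An unbiased estimator of \(\mu\{W\ge0\}\) with variance at most \(\eps^2\) can be computed at cost \(\poly(n,q,B)\,\eps^{-6/(6-\omega)}\), where \(6/(6-\omega)<1.66\).
\end{theorem}

\begin{remark}[Permutation tests]
Given the pooled data, a kernel two-sample statistic (Gretton et al., 2012) with rational kernel values is, after scaling, a pairwise statistic of the labels \(x\in\{0,1\}^n\). Subtract its observed value and call the result \(W\). Let the \(\mu_i\) be Bernoulli distributions with mean \(n_1/n\), where \(n_1\) is the size of the first group. For an integer \(\Lambda>\max|W|\), the permutation p-value equals
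\[
\frac{\mu\{W-\Lambda(\sum_ix_i-n_1)^2\ge0\}}{\mu\{\sum_ix_i=n_1\}} .
\]
The denominator is known, and it is at least \(1/(n+1)\) because \(n_1\) is a mode of the binomial distribution. Hence Theorem~\ref{thm:cdf} applies to the p-value.
\end{remark}

\section{Recombined estimation}
\label{sec:recombined}

In this section \(F:\X\to\mathbb{C}\) is arbitrary. Fix integers \(s,M\ge1\) and draw independent vectors \(X^{r,\ell}\sim\mu\) for \(r=1,\ldots,s\) and \(\ell=1,\ldots,M\). We denote by \(\PP^r_{a:b}\) the empirical distribution of \(X^{r,1}_{a:b},\ldots,X^{r,M}_{a:b}\).

\subsection{Expansion with a product remainder}

\begin{definition}[One-coordinate corrections]
For \(0\le a<i\le n\), define a signed measure on \(\X_{a:i}\) by
\[
D^r_{a:i}=\PP^r_{a:i-1}\otimes\mu_i-\PP^r_{a:i}
=\frac1M\sum_{\ell=1}^M\delta_{X^{r,\ell}_{a:i-1}}\otimes\big(\mu_i-\delta_{X^{r,\ell}_i}\big).
\]
\end{definition}

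We have \(D^r_{a:i}\otimes\mu_{i:n}=\PP^r_{a:i-1}\otimes\mu_{i-1:n}-\PP^r_{a:i}\otimes\mu_{i:n}\). Summing over \(i\) gives
\begin{equation}
\mu_{a:n}=\PP^r_{a:n}+\sum_{i=a+1}^nD^r_{a:i}\otimes\mu_{i:n},\qquad 0\le a\le n .
\label{eq:duhamel}
\end{equation}
The right side still involves the expensive integrals \(\mu_{i:n}\). We expand each of them by \eqref{eq:duhamel} again, using a new sample each time.

\begin{definition}[Recombined estimator]
The recombined estimator of order \(s\) is \(Q_sF\), where
\begin{equation}
Q_s=\sum_{r=0}^{s-1}\;\sum_{0=i_0<i_1<\cdots<i_r\le n}
D^1_{i_0:i_1}\otimes\cdots\otimes D^r_{i_{r-1}:i_r}\otimes\PP^{r+1}_{i_r:n}.
\label{eq:Q}
\end{equation}
\end{definition}

Thus \(Q_1F\) is the ordinary sample mean, and
\[
Q_2F=Q_1F+\frac1{M^2}\sum_{i=1}^n\sum_{\ell,\ell'=1}^M(E_iF-F)\big(X^{1,\ell}_{0:i},X^{2,\ell'}_{i:n}\big).
\]
The error of the estimator is given exactly by
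\begin{equation}
\mu-Q_s=\sum_{0=i_0<i_1<\cdots<i_s\le n}
D^1_{i_0:i_1}\otimes\cdots\otimes D^s_{i_{s-1}:i_s}\otimes\mu_{i_s:n}.
\label{eq:R}
\end{equation}
For \(s=1\) this is \eqref{eq:duhamel}. To pass from \(s\) to \(s+1\), apply \eqref{eq:duhamel} with \(r=s+1\) and \(a=i_s\) to the last factor of each summand.

\subsection{Variance of the remainder}

Each summand in \eqref{eq:R} contains \(s\) independent centred factors. Different summands turn out to be orthogonal, so the variance can be computed exactly.

\begin{proposition}[Variance identity]
\label{prop:var}
For every \(F:\X\to\mathbb{C}\) we have \(\EE Q_sF=\mu F\) and
\[
\EE|Q_sF-\mu F|^2=\frac1{M^s}\sum_{|S|\ge s}\binom{|S|-1}{s-1}\|F_S\|^2
\le\frac{n^{s-1}\var(F)}{M^s}.
\]
\end{proposition}

\begin{proof}
For \(I=\{i_1<\cdots<i_s\}\subset\{1,\ldots,n\}\), put
\[
G_I=\prod_{i\in I}(E_i-\Id)\prod_{j>i_s}E_j\,F ,
\]
which depends only on \(x_{0:i_s}\). For \(x^1,\ldots,x^s\in\X\), put
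\[
h_I(x^1,\ldots,x^s)=G_I\big(x^1_{0:i_1},x^2_{i_1:i_2},\ldots,x^s_{i_{s-1}:i_s}\big),
\qquad h=\sum_Ih_I .
\]
By \eqref{eq:R},
\begin{equation}
\mu F-Q_sF=M^{-s}\sum_{\ell_1,\ldots,\ell_s=1}^M h\big(X^{1,\ell_1},\ldots,X^{s,\ell_s}\big).
\label{eq:ustat}
\end{equation}
For each \(r\) we have \(E_{i_r}G_I=0\), so \(h_I\) integrates to zero in the single coordinate \(x^r_{i_r}\). We use this twice.

First, \(h\) integrates to zero in each of its \(s\) arguments, which proves unbiasedness. If two index tuples in \eqref{eq:ustat} differ in position \(r\), the vector \(X^{r,\ell_r}\) of the first does not occur in the second. Integrating over that vector shows that the two summands are orthogonal. Therefore
\[
\EE|Q_sF-\mu F|^2=M^{-s}\mu^{\otimes s}|h|^2 .
\]

Second, let \(J=\{j_1<\cdots<j_s\}\) differ from \(I\). After exchanging \(I\) and \(J\) if necessary, there is an \(r\) with \(i_r>j_r\). The function \(h_J\) uses no coordinate of \(x^r\) beyond \(j_r\), so it does not depend on \(x^r_{i_r}\). Hence \(h_I\) and \(h_J\) are orthogonal. Under \(\mu^{\otimes s}\), the argument of \(G_I\) in the definition of \(h_I\) has distribution \(\mu_{0:i_s}\). It follows that \(\mu^{\otimes s}|h|^2=\sum_I\|G_I\|^2\).

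Finally, \eqref{eq:hoeffding} gives
\[
G_I=(-1)^s\sum_{S:\;I\subset S\subset\{1,\ldots,i_s\}}F_S .
\]
A set \(S\) occurs here if and only if \(I\subset S\) and \(\max I=\max S\). For \(|S|\ge s\) there are \(\binom{|S|-1}{s-1}\) such sets \(I\), and otherwise there are none.
\end{proof}

\subsection{Representation by grids}

\begin{definition}[Grid mean]
An \(s\)-grid of side \(M\) consists of cut points \(0=b_0\le b_1\le\cdots\le b_s=n\) and, for each block \(r=1,\ldots,s\), a list \(y^{r,1},\ldots,y^{r,M}\) of points of \(\X_{b_{r-1}:b_r}\). Repetitions and empty blocks are allowed. The corresponding grid mean of \(F\) is
\[
M^{-s}\sum_{\ell_1,\ldots,\ell_s=1}^MF\big(y^{1,\ell_1},\ldots,y^{s,\ell_s}\big).
\]
\end{definition}

Each correction is a linear combination of at most \(q+1\) uniform distributions on lists of length \(M\), since
\[
D^r_{a:i}=\sum_{z\in\X_i}\mu_i(z)\,\PP^r_{a:i-1}\otimes\delta_z-\PP^r_{a:i}.
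\]
Inserting this in \eqref{eq:Q} expresses \(Q_sF\), with known coefficients, as a linear combination of at most
\begin{equation}
\sum_{r=0}^{s-1}\binom nr(q+1)^r
\label{eq:number}
\end{equation}
means over \(s\)-grids of side \(M\). By Proposition~\ref{prop:var}, accuracy \(\eps\) requires a side of order only \(\eps^{-2/s}\). Each grid still has of order \(\eps^{-2}\) points, in agreement with the black-box lower bound, but it has a much shorter description.

\section{Computation of the estimators}
\label{sec:computation}

\subsection{Pairwise products}
\label{sec:pair}

We prove Theorem~\ref{thm:pair}. Take \(s=3\) and \(M=\lceil(n^2N)^{1/3}\rceil\). By Proposition~\ref{prop:var}, \(Q_3F\) is unbiased and has variance at most \(\var(F)/N\).

We evaluate each grid mean by the three-way splitting of Ne\v{s}et\v{r}il and Poljak (1985) and Williams (2005). Assign each factor \(f_{ij}\) to one of the pairs of blocks \((1,2)\), \((2,3)\), \((3,1)\) whose union contains \(i\) and \(j\). Let \(A_{12}(\ell_1,\ell_2)\) be the product of the factors assigned to \((1,2)\), evaluated at \((y^{1,\ell_1},y^{2,\ell_2})\), and define \(A_{23}\) and \(A_{31}\) in the same way. The grid mean is
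\[
M^{-3}\operatorname{tr}(A_{12}A_{23}A_{31}).
\]
Forming the matrices costs \(O(n^2M^2)\), and the trace costs \(O(M^\omega)\). By \eqref{eq:number} there are \(O(n^2q^2)\) grids, so the total cost is
\[
O\{n^2q^2(n^2M^2+M^\omega)\}=O(q^2n^6N^{\omega/3}).
\]
This proves the theorem.

The estimator is linear in \(F\), and its variance bound holds for every \(F\). Consequently, if \(F\) is a linear combination of \(L\) pairwise products, the variance \(\var(F)/N\) is attained at \(L\) times this cost. We use this extension in Section~\ref{sec:cdf}.

\subsection{Disjunctive formulas}
\label{sec:dnf}

We prove parts (a) and (b) of Theorem~\ref{thm:dnf}; part (c) is proved in Appendix B. Following Karp and Luby (1983), we classify a point by the first term that it satisfies. Put
\[
p_j=\mu T_j,\qquad \mu^{(j)}=\mu(\,\cdot\mid T_j=1),\qquad
F_j=\prod_{l<j}(1-T_l),\qquad \theta_j=\mu^{(j)}F_j .
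\]
Then \(p=\sum_jp_j\theta_j\) and \(p_j\le p\). The \(p_j\) are explicit products, and each \(\mu^{(j)}\) is a known product distribution under which \(F_j\) has variance at most \(\theta_j\). Let \(\hat\theta_j\) be independent recombined estimators of order \(s\), formed under \(\mu^{(j)}\), and put \(\hat p=\sum_jp_j\hat\theta_j\). By Proposition~\ref{prop:var}, \(\hat p\) is unbiased and
\begin{equation}
\EE(\hat p-p)^2\le\frac{n^{s-1}}{M^s}\sum_jp_j^2\theta_j\le\frac{n^{s-1}p^2}{M^s}.
\label{eq:relative}
\end{equation}

If all terms have width at most two, each \(F_j\) is a pairwise product. Take \(s=3\) and \(M=\lceil(3n^2\eps^{-2})^{1/3}\rceil\). Chebyshev's inequality and Section~\ref{sec:pair} give part (b).

For arbitrary terms, take \(s=2\) and \(M=\lceil3\sqrt n/\eps\rceil\). By \eqref{eq:relative}, the relative error exceeds \(\eps\) with probability at most \(1/9\). On a \(2\)-grid every term factorizes over the blocks as \(T_l(y,z)=T_l'(y)T_l''(z)\). Associate with the two lists the binary vectors
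\[
u_a=\big(T_l'(y^{1,a})\big)_{l<j},\qquad v_b=\big(T_l''(y^{2,b})\big)_{l<j},
\]
padded with zeros to length \(m\). Then \(F_j(y^{1,a},y^{2,b})=\one\{u_a\cdot v_b=0\}\), so the grid mean is the proportion of orthogonal pairs. The following is a randomized version of a result of Chan and Williams (2021). Appendix A gives a proof that covers all \(m\).

\begin{lemma}[Orthogonal pairs]
\label{lem:ov}
Given two lists of \(M\ge2\) vectors in \(\{0,1\}^m\) and \(0<\eta<1/2\), the number of orthogonal pairs can be found, with error probability at most \(\eta\), at cost
\[
\poly(m)\,M^{2-1/\{100\log(m+1)\}}\log(1/\eta).
\]
\end{lemma}

There are \(O(mnq)\) grids in total. Choose \(\eta\) so that their error probabilities sum to \(1/9\). The algorithm then succeeds with probability at least \(7/9\), and since \(M\le4\sqrt n/\eps\), its cost satisfies the first bound in part (a). For the second bound, put \(x=\log(m+1)\) and \(y=\log(1/\eps)\). The inequality \(x+y/(100x)\ge\sqrt y/5\) gives
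\[
\eps^{1/\{100\log(m+1)\}}\le(m+1)\,2^{-\sqrt{\log(1/\eps)}/5},
\]
which completes the proof of part (a).

\begin{remark}[Probabilistic databases]
Suppose that each width-two term \(T_j\) is active only with probability \(\sigma_j\), independently of everything else. The proof of part (b) applies with \(p_j=\sigma_j\,\mu T_j\) and \(F_j=\prod_{l<j}(1-\sigma_lT_l)\). It therefore covers the basic \#P-hard query \(\exists x\,\exists y\;R(x)\wedge S(x,y)\wedge T(y)\) on a database with independent tuples (Dalvi and Suciu, 2007).
\end{remark}

\subsection{Pairwise statistics}
\label{sec:cdf}

The function \(\one\{W\ge0\}\) is a linear combination of pairwise products by Fourier inversion, but that combination can have exponentially many terms in \(B\). We instead use a short random Fourier sum and correct its error by ordinary sampling. The levels are combined as in multilevel Monte Carlo (Heinrich, 2001; Giles, 2008).

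\begin{lemma}[Point probabilities]
\label{lem:zero}
Let \(V\) be a pairwise statistic with table entries less than \(2^B\) in absolute value, and let \(N\ge1\). An unbiased estimator of \(\mu\{V=0\}\) with variance at most \(3/N\) can be computed at cost \(\poly(n,q,B)\,N^{3/(6-\omega)}\).
\end{lemma}

\begin{proof}
Draw \(\zeta\) uniformly from the unit circle, and put
\[
K_j(x)=2^{-j}\sum_{t=0}^{2^j-1}\zeta^{tV(x)},\qquad
J=\Big\lfloor\frac{3-\omega}{6-\omega}\log N\Big\rfloor .
\]
Since \(K_0=1\), we have
\begin{equation}
\one\{V=0\}=1+\sum_{j=1}^J(K_j-K_{j-1})+\big(\one\{V=0\}-K_J\big).
\label{eq:levels}
\end{equation}
If \(V(x)=0\), all the differences in \eqref{eq:levels} vanish at \(x\). If \(V(x)\ne0\), the random variables \(\zeta^{tV(x)}\), \(t\ge0\), are orthonormal. Both \(K_j(x)\) and \(K_j(x)-K_{j-1}(x)\) are sums of \(2^j\) of them with coefficients \(\pm2^{-j}\). Hence
\begin{equation}
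\EE_\zeta\|K_j-K_{j-1}\|^2\le2^{-j},\qquad
\EE_\zeta\|\one\{V=0\}-K_J\|^2\le2^{-J}.
\label{eq:levelvar}
\end{equation}

Given \(\zeta\), we estimate the means of the differences independently. Each \(\zeta^{tV}\) is a pairwise product. To \(K_j-K_{j-1}\) we therefore apply the estimator of Section~\ref{sec:pair}, with \(L=2^j\) and with \(N\) replaced by
\[
N_j=N2^{-j}(J-j+1)^2\ge1 .
\]
For the last difference we use the mean of \(\lceil N2^{-J}\rceil\) independent evaluations. The resulting estimator is unbiased for \(\mu\{V=0\}\) for every \(\zeta\). Its variance is thus the expectation of its conditional variance, which by \eqref{eq:levelvar} is at most
\[
\frac1N\sum_{j=1}^J\frac1{(J-j+1)^2}+\frac1N\le\frac3N .
\]

We bound the cost up to factors \(\poly(n,q,B)\). The tables of \(\zeta^V\) are obtained by repeated squaring, and those of \(\zeta^{tV}\), \(t\le2^J\), by successive multiplication. Since \(\omega<3\), these tables and the first \(J\) differences cost
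\[
O\Big(2^J+\sum_{j=1}^J2^jN_j^{\omega/3}\Big)=O\big(N^{\omega/3}2^{J(1-\omega/3)}\big)=O\big(N^{3/(6-\omega)}\big).
\]
At a point with \(V(x)\ne0\) we have, almost surely,
\[
K_J(x)=2^{-J}\,\frac{\zeta^{2^JV(x)}-1}{\zeta^{V(x)}-1},
\]
which is computed from the tables in \(O(n^2)\) operations. The last difference therefore costs \(O(N2^{-J})=O(N^{3/(6-\omega)})\).
\end{proof}

To prove Theorem~\ref{thm:cdf}, we reduce the inequality to equalities by truncating binary expansions, a device used by Vassilevska Williams and Williams (2013). Put \(\nu=n(n+1)/2\) and
\[
W_t(x)=\sum_{i\le j}\lfloor2^{-t}w_{ij}(x_i,x_j)\rfloor,\qquad t=0,\ldots,B .
\]
Then \(W_0=W\), \(W_B\le0\) and \(0\le W_t-2W_{t+1}\le\nu\). In particular, \(W_{t+1}\ge0\) implies \(W_t\ge0\). Thus \(\{W\ge0\}\) is the disjoint union of \(\{W_B=0\}\) and the events \(\{W_{t+1}<0\le W_t\}\), \(0\le t<B\). Each of the latter is in turn the disjoint union of the events
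\[
\{W_{t+1}=a,\;W_t=b\},\qquad a\in\{-\nu,\ldots,-1\},\quad b\in\{0,\ldots,\nu-1\}.
\]
Since \(|W_t-b|<\nu2^{B+1}\), such an event equals \(\{V=0\}\) for the pairwise statistic
\[
V=(W_t-b)+\nu2^{B+1}(W_{t+1}-a),
\]
whose tables have \(O(B+\log n)\) bits. We have obtained at most \(H=1+B\nu^2\) disjoint events. Applying Lemma~\ref{lem:zero} to each of them independently with \(N=3H\eps^{-2}\), and adding the estimates, proves Theorem~\ref{thm:cdf}.

\section{Concluding remarks}
\label{sec:conclusion}

Theorems~\ref{thm:dnf}--\ref{thm:cdf} show that the Monte Carlo dependence on the accuracy is not optimal for any of the three targets. They are statements about high accuracy. Our polynomial factors are larger than those of plain sampling, so the exponents in Theorems~\ref{thm:pair} and~\ref{thm:cdf} pay off once \(1/\eps\) exceeds a fixed power of the input size. The bound in Theorem~\ref{thm:dnf}(a) pays off once \(\log(1/\eps)\) exceeds a constant times the squared logarithm of that size. We make no claim about practical running times, although Strassen's value \(\omega=\log 7\) already gives exponents below \(1.88\) in the pairwise problems.

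We have not determined the optimal exponents. The following standard observations limit how far they can fall. A scheme for general disjunctive formulas with cost \(\poly(n,m)\eps^{-a}\), run with \(\eps=2^{-n-2}\), decides whether a formula is a tautology at cost \(\poly(n,m)2^{an}\). Thus \(a<1\) would contradict the randomized strong exponential time hypothesis in our cost model. Similarly, an additive scheme with exponent \(a\) for pairwise products, run with \(\eps=v^{-k}/4\), detects a \(k\)-clique in a graph on \(v\) vertices at cost \(O_k(v^{ak+C})\), with \(C\) independent of \(k\). Thus \(a<\omega/3\) would improve on the bound of Ne\v{s}et\v{r}il and Poljak (1985) for all large \(k\).

For unrestricted disjunctive formulas, our saving in the exponent tends to zero as \(m\) grows, and we do not know whether a fixed saving is possible. Section~\ref{sec:dnf} shows that it would follow from any algorithm that counts orthogonal pairs at cost \(\poly(m)M^{2-\delta}\) for some \(\delta>0\). A proof that the exponent two is optimal would therefore also prove a nearly quadratic lower bound for that problem.

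\appendix

\section*{Appendix A}
\subsection*{Counting orthogonal pairs}

We prove Lemma~\ref{lem:ov} by the polynomial method of Abboud, Williams and Yu (2015) and Chan and Williams (2021). We use the theorem of Coppersmith (1982), for which see also Williams (2018): if \(K\le L^{0.17}\), an \(L\times K\) matrix and a \(K\times L\) matrix can be multiplied with \(L^2(\log L)^{O(1)}\) arithmetic operations.

Denote the lists by \(u_1,\ldots,u_M\) and \(v_1,\ldots,v_M\), and put
\[
\gamma=\frac1{50\log(m+1)},\qquad h=\lfloor\gamma\log M\rfloor,\qquad g=2^h .
\]
If \(h\le1\), then \(M^\gamma<4\), and checking all pairs costs \(O(mM^{2-\gamma})\). Assume therefore that \(h\ge2\), and put \(r=h+3\) and \(t=2h+4\le4h\). Divide the first list into \(L=\lceil M/g\rceil\) groups of at most \(g\) vectors.

Draw independent uniform subsets \(R_1,\ldots,R_r\) of \(\{1,\ldots,m\}\). For \(I\subset\{1,\ldots,r\}\), let \(R_I\) be the symmetric difference of the \(R_i\) with \(i\in I\). Define
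\[
\Phi(u,v)=\prod_{i=1}^r\Big\{1+\prod_{j\in R_i}(1-2u_jv_j)\Big\}
=\sum_I\prod_{j\in R_I}(1-2u_jv_j).
\]
This function takes values in \(\{0,2^r\}\). It equals \(2^r\) if \(u\cdot v=0\), and otherwise it equals \(2^r\) with probability \(2^{-r}\). For a group \(G\) and an index \(b\), the integer
\[
C(G,b)=\sum_{a\in G}\Phi(u_a,v_b)
\]
is therefore \(2^r\) times the number of orthogonal pairs in \(G\times\{b\}\), with probability at least \(1-g2^{-r}=7/8\). Also \(0\le C(G,b)\le2^rg<2^t\), so it suffices to compute \(C(G,b)\) modulo \(2^t\).

Write \(u^J=\prod_{j\in J}u_j\) and \(c_J=(-2)^{|J|}\,\#\{I:J\subset R_I\}\). Expanding the products gives
\[
C(G,b)\equiv\sum_{|J|<t}\Big(c_J\sum_{a\in G}u_a^J\Big)v_b^J\pmod{2^t}.
\]
The right side is an entry of the product of an \(L\times K\) and a \(K\times M\) integer matrix, where
\[
K\le(m+1)^t\le(m+1)^{4\gamma\log M}=M^{0.08}.
\]
As \(g\le M^{0.02}\), we have \(L\ge M^{0.98}\) and \(K\le L^{0.17}\). The two matrices can be formed at cost \(\poly(m)M^{1.1}\). Dividing the columns of the second into at most \(g\) blocks of at most \(L\) columns, and using \(g>M^\gamma/2\), we obtain their product at cost
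\[
gL^2(\log M)^{O(1)}=M^{2-\gamma}(\log M)^{O(1)} .
\]

Repeat the computation \(O\{\log(M/\eta)\}\) times with independent subsets and take the median for each \((G,b)\). By Hoeffding's inequality and a union bound, all the medians are correct with probability at least \(1-\eta\). Their sum divided by \(2^r\) is then the required count. Finally, for each constant \(C\) we have \((\log M)^C=O(\gamma^{-C}M^{\gamma/2})\). The total cost is thus \(\poly(m)M^{2-\gamma/2}\log(1/\eta)\), as claimed.

\section*{Appendix B}
\subsection*{Formulas of bounded width on uniform bits}

Theorem~\ref{thm:dnf}(c) follows by combining pairwise independent sampling (Chor and Goldreich, 1989) with the following result of Lokshtanov et al.\ (2017). There is an absolute constant \(c>0\) such that, for each fixed \(k\), the common zeros in \(\mathbb{F}_2^d\) of a system of polynomials of degree at most \(k\) can be counted deterministically in time \(2^{(1-c/k)d}\) times a polynomial in the length of the system.

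Let \(d=\lceil\log(3\cdot2^k\eps^{-2})\rceil\), and draw independent uniform \(A\in\mathbb{F}_2^{n\times d}\) and \(b\in\mathbb{F}_2^n\). The points \(Ay+b\), \(y\in\mathbb{F}_2^d\), are uniform and pairwise independent. Let \(\hat p\) be the proportion of \(y\) for which \(Ay+b\) satisfies the formula. This estimator is unbiased, and since \(p\ge2^{-k}\), its variance is at most \(2^{-d}p\le\eps^2p^2/3\). Chebyshev's inequality gives the required accuracy.

It remains to compute \(\hat p\). The integer \(2^d(1-\hat p)\) is the number of solutions of
\[
T_j(Ay+b)=0,\qquad j=1,\ldots,m .
\]
Each left side is a product of at most \(k\) affine functions over \(\mathbb{F}_2\). It is hence a polynomial of degree at most \(k\) with at most \((d+1)^k\) monomials. The solutions can therefore be counted at cost
\[
O_k\big\{\poly(n,m)\,d^{O(k)}\,\eps^{-2+2c/k}\big\}
=O_k\big\{\poly(n,m)\,\eps^{-2+c/k}\big\}.
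\]

\section*{References}
\begingroup
\small
\setlength{\parindent}{0pt}
\setlength{\parskip}{3pt}

Abboud, A., Williams, R. and Yu, H. (2015). More applications of the polynomial method to algorithm design. \emph{Proc. SODA}.

Anand, K., Feng, W., Freifeld, G., Guo, H. and Wang, J. (2025). Approximate counting for spin systems in sub-quadratic time. \emph{TheoretiCS} 4.

Bang, H. and Robins, J. M. (2005). Doubly robust estimation in missing data and causal inference models. \emph{Biometrics} 61.

Bremner, M. J., Montanaro, A. and Shepherd, D. J. (2016). Average-case complexity versus approximate simulation of commuting quantum computations. \emph{Phys. Rev. Lett.} 117.

Burkhardt, P., Harris, D. G. and Schmitt, K. T. (2026). Scalable algorithms for approximate DNF model counting. arXiv:2601.10511.

Canetti, R., Even, G. and Goldreich, O. (1995). Lower bounds for sampling algorithms for estimating the average. \emph{Inform. Process. Lett.} 53.

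Chan, T. M. and Williams, R. R. (2021). Deterministic APSP, orthogonal vectors, and more: quickly derandomizing Razborov--Smolensky. \emph{ACM Trans. Algorithms} 17.

Chor, B. and Goldreich, O. (1989). On the power of two-point based sampling. \emph{J. Complexity} 5.

Coppersmith, D. (1982). Rapid multiplication of rectangular matrices. \emph{SIAM J. Comput.} 11.

Dalvi, N. and Suciu, D. (2007). Efficient query evaluation on probabilistic databases. \emph{VLDB J.} 16.

Dell, H. and Lapinskas, J. (2021). Fine-grained reductions from approximate counting to decision. \emph{ACM Trans. Comput. Theory} 13.

Efron, B. and Stein, C. (1981). The jackknife estimate of variance. \emph{Ann. Statist.} 9.

Giles, M. B. (2008). Multilevel Monte Carlo path simulation. \emph{Oper. Res.} 56.

Gill, R. D. and Johansen, S. (1990). A survey of product-integration with a view toward application in survival analysis. \emph{Ann. Statist.} 18.

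Gopalan, P., Meka, R., Raghavendra, P., Singhal, M. and Wigderson, A. (2025). The communication complexity of distributed estimation. Preprint.

Gopalan, P., Meka, R. and Reingold, O. (2013). DNF sparsification and a faster deterministic counting algorithm. \emph{Comput. Complexity} 22.

Gretton, A., Borgwardt, K. M., Rasch, M. J., Sch\"olkopf, B. and Smola, A. (2012). A kernel two-sample test. \emph{J. Mach. Learn. Res.} 13.

Heinrich, S. (2001). Multilevel Monte Carlo methods. In \emph{Large-Scale Scientific Computing}. Springer.

Karp, R. M. and Luby, M. (1983). Monte-Carlo algorithms for enumeration and reliability problems. \emph{Proc. FOCS}.

Karp, R. M., Luby, M. and Madras, N. (1989). Monte-Carlo approximation algorithms for enumeration problems. \emph{J. Algorithms} 10.

Kuntz, J., Crucinio, F. R. and Johansen, A. M. (2022). Product-form estimators: exploiting independence to scale up Monte Carlo. \emph{Stat. Comput.} 32.

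Lokshtanov, D., Paturi, R., Tamaki, S., Williams, R. and Yu, H. (2017). Beating brute force for systems of polynomial equations over finite fields. \emph{Proc. SODA}.

Ne\v{s}et\v{r}il, J. and Poljak, S. (1985). On the complexity of the subgraph problem. \emph{Comment. Math. Univ. Carolin.} 26.

Robins, J., Li, L., Tchetgen, E. and van der Vaart, A. (2008). Higher order influence functions and minimax estimation of nonlinear functionals. In \emph{Probability and Statistics: Essays in Honor of David A. Freedman}. IMS.

Schmitt, M. and Wanka, R. (2013). Exploiting independent subformulas: a faster approximation scheme for \#\(k\)-SAT. \emph{Inform. Process. Lett.} 113.

Soos, M., Sarkar, U., Aggarwal, D., Chakraborty, S., Meel, K. S. and Obremski, M. (2024). Engineering an efficient approximate DNF-counter. arXiv:2407.19946.

T\v{e}tek, J. (2022). Approximate triangle counting via sampling and fast matrix multiplication. \emph{Proc. ICALP}.

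Vassilevska Williams, V. and Williams, R. (2013). Finding, minimizing, and counting weighted subgraphs. \emph{SIAM J. Comput.} 42.

Vassilevska Williams, V., Xu, Y., Xu, Z. and Zhou, R. (2024). New bounds for matrix multiplication: from alpha to omega. \emph{Proc. SODA}.

Williams, R. (2005). A new algorithm for optimal 2-constraint satisfaction and its implications. \emph{Theoret. Comput. Sci.} 348.

Williams, R. R. (2018). Faster all-pairs shortest paths via circuit complexity. \emph{SIAM J. Comput.} 47.

\endgroup

\end{document}
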